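\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cl}{Cl}

\title[The compactly supported assembly map]{Injectivity of the compactly supported assembly map for Lie groupoids}
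\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K56; Secondary 19K35, 22A22}
\keywords{Lie groupoids, index theory, $K$-theory, assembly map, transfer}

\begin{document}

\begin{abstract}
The index of an elliptic operator on a Lie groupoid is represented by a compactly supported idempotent, and information can be lost in passing to the $C^*$-algebra. We prove that none is lost before that passage. For every second countable locally compact Hausdorff groupoid with a Haar system, the assembly map from topological $K$-theory to the $K$-theory of the compactly supported convolution algebra, taken modulo homotopy, is injective. We also prove that the $C^*$-class of every compactly supported idempotent lies in the image of the Baum--Connes map. Both results are integral and allow arbitrary coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Index theory on a Lie groupoid $G\rightrightarrows X$ contains the index theories of families, coverings, foliations and homogeneous spaces. An elliptic pseudodifferential $G$-operator $P$ gives rise to three classes:
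\begin{itemize}
\item a topological class $[P]\in\Kt_0(G)$, which depends only on the symbol;
\item an index $\ind P\in K_0(C_c^\infty(G))$;
\item the image of that index in $K_0(C^*_r(G))$.
\end{itemize}
The Baum--Connes conjecture predicted that the first and third groups coincide. It is false for groupoids \cite{HLS}, and both injectivity and surjectivity have recently been disproved for discrete groups \cite{O1,O2}.

Carrillo Rouse proposed to stop before the completion. In \cite{CR1} he divided $K_0(C_c^k(G))$ by homotopy and obtained an index morphism $\ind_a^{h,k}:K^0(A^*G)\to K_0^{h,k}(G)$, from which numerical invariants should be easier to extract. In \cite{CR2} he built a corresponding assembly map for foliations. This raises two questions. How much of the topological class does the compactly supported index remember? And can a compactly supported idempotent have a $C^*$-class which is not an index?

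We answer both. For a $G$-$C^*$-algebra $A$, let $K^c(A)$ be $K_0(C_c(G;A\otimes\cK))$ modulo homotopy. The assembly map $\mu$ for the full crossed product factors as
\[
\Kt_0(G;A)\xrightarrow{\ \mu_c\ }K^c(A)\xrightarrow{\ j\ }K_0(A\rtimes G).
\]

\begin{theorem}\label{main}
Let $G$ be a second countable locally compact Hausdorff groupoid with a Haar system, and let $A$ be a separable $G$-$C^*$-algebra. Then
\begin{enumerate}
\item $\mu_c$ is injective;
\item $j$ and $\mu$ have the same image.
\end{enumerate}
\end{theorem}

We now explain what this says about the index, what was known, and how the proof goes.

\begin{itemize}
\item[(a)] For a Hausdorff Lie groupoid with compact base there is a commutative diagram
\[
\xymatrix{
K^0(A^*G)\ar[d]\ar[rr]^{\ind_a^{h,k}} && K_0^{h,k}(G)\ar[d]\\
\Kt_0(G)\ar[rr]^{\mu_c} && K^c(C(X))\ar[r]^j & K_0(C^*(G)).
}
\]
So $\ind_a^{h,k}$ determines the whole topological class, torsion included, already for $k=0$. Every numerical invariant of $[P]$ is an invariant of this index.

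\item[(b)] For discrete groups and \'etale groupoids, cyclic cocycles detect characteristic numbers of the index \cite{CM,Co}. Yu proved rational injectivity of the assembly map for group algebras over the Schatten class operators \cite{Yu}. These methods need smoothness or summability and do not see torsion. For a general Lie groupoid, Pflaum, Posthuma and Tang treat the cocycles coming from differentiable groupoid cohomology \cite{PPT}. Integral results were available under geometric hypotheses such as hyperbolicity, the Haagerup property or amenability at infinity \cite{Tu1,Tu2,La,CT,Ma}. The closest unconditional results to (2) are the recent proofs of the Bass conjectures \cite{O3,O4}, which concern traces of idempotents for discrete groups.

\item[(c)] We transfer a compactly supported invertible element to the differential forms on a space of paths in $G$. On that space we construct an almost equivariant map to the regular representation, bounded away from zero, whose derivative is small in \emph{trace norm}. The transferred element then almost commutes with a Bott element. The map is built in two stages. For paths of length $n$, the first stage has a derivative of Hilbert--Schmidt norm $O(n^{-1/2})$. The second uses that the paths have entropy $O(n)$, and has a derivative of Hilbert--Schmidt norm $O((n/\log n)^{1/2})$.
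\end{itemize}

Several ingredients are borrowed. Transfers along homotopy actions come from work on the Farrell--Jones conjecture \cite{BLR,BL}. The first stage is a version of the embedding of Besson, Courtois and Gallot \cite{BCG}. The second combines Maurey's empirical method with an identity akin to the relation between information and mean square error \cite{GSV}. As far as we know, the idea of exploiting that an idempotent involves only exponentially many paths of a given length originates in \cite{O3,O4}. Lemma \ref{lift} and Section 3 adapt constructions of Higson--Kasparov \cite{HK}, Tu \cite{Tu2} and Kasparov--Skandalis \cite{KS}. We include proofs because our actions on Hilbert spaces are not proper.

Section 2 defines $\mu_c$. Section 3 reduces the theorem to a vanishing statement. Section 4 constructs the map on the space of paths, which is the main point of the paper. Section 5 carries out the transfer, and Section 6 proves the theorem and applies it to the index.

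\section{Groupoids and compactly supported $K$-theory}

From now on $G$ is as in Theorem \ref{main}, with left Haar system $(\lambda^x)$ on the fibres $G^x=r^{-1}(x)$. All $G$-algebras are separable $C^*$-algebras, and tensor products are maximal and taken over $X$. A $C^*$-algebra with a continuous morphism from $G$ to its automorphism group is regarded as a $G$-algebra by tensoring with $C_0(X)$. \emph{Contractible} means equivariantly contractible. We put $\cS=C_0(\R)$.

The convolution algebra $C_c(G;A)$ and the full crossed product $A\rtimes G$ are exact functors of $A$. The norm of $A\rtimes G$ is dominated by
\[
\|a\|_I=\sup_x\ \max\Big(\int\|a(g)\|\,d\lambda^x(g),\ \int\|a(g^{-1})\|\,d\lambda^x(g)\Big).
\]

A proper $G$-space $Z$ has a cut-off function $c\ge0$, with $\int c(g^{-1}z)^2d\lambda^x(g)=1$ for $z$ over $x$. It has compact support if $Z$ is $G$-compact. The functions
\begin{equation}\label{nu}
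\nu_z(g)=c(g^{-1}z)
\end{equation}
form a continuous equivariant family of unit vectors in $L^2(G^x)$.

The group $\Kt_*(G;A)$ is the limit of $KK^G_*(C_0(Z),A)$ over proper $G$-compact spaces $Z$. We use two known facts.

\begin{itemize}
\item[(F1)] \cite{LG,Tu1,Tu2} The theory $KK^G$ has products, Bott periodicity and descent, and $\mu$ is natural for it. Equivariant Morita equivalences are invertible in $KK^G$. So are surjections which have a contractible kernel and an equivariant completely positive contractive section.
\item[(F2)] \cite[Proposition 6.25]{Tu1} If $Y$ is proper and $G$-compact and $P$ is a $G\ltimes Y$-algebra, the composition
\[
KK_*^{G\ltimes Y}(C_0(Y),P)\to\Kt_*(G;P)\xrightarrow{\mu}K_*(P\rtimes G)
\]
is bijective.
\end{itemize}

\begin{definition}
$K^c(A)$ is the cokernel of
\[
e_0-e_1:K_0\big(C_c(G;C([0,1],A)\otimes\cK)\big)\to K_0\big(C_c(G;A\otimes\cK)\big),
\]
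where $K_0$ is algebraic $K$-theory and $e_0,e_1$ are the evaluations. The morphism $j$ is induced by completion.
\end{definition}

Let $(\cE,T)$ be a cycle for $KK^G(C_0(Z),A)$. The function $p(g)=c\cdot g(c)$ is an idempotent in the convolution ring of bounded, strictly continuous, compactly supported sections of $r^*\mathcal L(\cE)$. Modulo the ideal $C_c(G;\cK(\cE))$, the odd operator $T$ commutes with $p$ and $(pTp)^2=p$. Hence $pTp$ has an index in $K_0$ of this ideal. An adjointable isometry $V:\cE\to\ell^2(A)$ gives a ring morphism
\begin{equation}\label{stab}
C_c(G;\cK(\cE))\to C_c(G;A\otimes\cK),\qquad f\mapsto\big(g\mapsto Vf(g)\,g(V)^*\big).
\end{equation}

\begin{definition}
$\mu_c[\cE,T]\in K^c(A)$ is the image of the index of $pTp$.
\end{definition}

Any two choices of $c$ or of $V$ are homotopic, and a homotopy of cycles is a cycle over $C([0,1],A)$. So $\mu_c$ is a well defined morphism on $\Kt_0(G;A)$, natural for equivariant $*$-homomorphisms, and $j\mu_c=\mu$.

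\begin{lemma}\label{lift}
Let $q:D\to P$ be a surjection of $G$-algebras with contractible kernel and with a $C_0(X)$-linear completely positive contractive section $\sigma$. If $P$ is a $G\ltimes Y$-algebra with $Y$ proper and $G$-compact, then $q$ is invertible in $KK^G$.
\end{lemma}

\begin{proof}
Put $\cK_G=\cK(L^2G)$. Let $p\in M(P\otimes\cK_G)$ be the invariant projection onto the vectors \eqref{nu} of $Y$. Choose $\chi\in C_c(G)$, $\chi\geq 0$, with $\chi cp=cp$, and $c'\in C_c(Y)$ with $0\le c'\le1$ and $c'c=c$. Lift $cp$ to $w\in M(D)\otimes\cK_G$. Set
\[
\sigma'(a)=\int g\big(\chi w\,\sigma(c'g^{-1}(a))\,w^*\chi\big)\,d\lambda(g),\qquad
e=\int g(\chi ww^*\chi)\,d\lambda(g).
\]
The multiplication operator $\int g(\chi^2)\,d\lambda(g)$ is bounded, so $e$ is an invariant multiplier and $\sigma'(a)\le e$ for $0\le a\le1$. If $a$ has compact support in $Y$, the first integral is over a compact set. So $\sigma'$ maps $P$ into $D\otimes\cK_G$. The images of $\sigma'(a)$ and $e$ are $ap$ and $p$.

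Let $D'$ be the preimage of $Pp\cong P$. Multiplying $\sigma'$ on both sides by $\max(e,1)^{-1/2}$ gives an equivariant completely positive contractive section of $D'\to P$. The algebras $D'$ and $Pp$ are invariant, full and hereditary in $D\otimes\cK_G$ and $P\otimes\cK_G$. Now apply (F1).
\end{proof}

\section{The algebra of the regular representation}

By the stabilization theorem, the field of real Hilbert spaces $L^2(G^x)\otimes\ell^2$ is trivial. We identify its fibres with one space $H$. Left translation becomes a strongly continuous morphism $U:G\to O(H)$. We identify $L^2(G^x)$ with its first copy in $H$.

Let $\gamma$ be the canonical map from $\R\oplus H$ to its complex Clifford $C^*$-algebra, with $\gamma(v)^2=|v|^2$. We ignore gradings. Consider the function $B(t,p)=\gamma(t,p)$ on $\R\times H$. Let $\cA$ be the $C^*$-algebra of bounded functions generated by the products $f(B)a$, with $f\in\cS$ and $a\in\Cl(H)$ constant. It carries an action of $G$ and an equivariant morphism
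\[
\beta:\cS\to\cA,\qquad\beta(f)=f(B).
\]

The functions $\varrho^2=B^2=t^2+|p|^2$ and $\{B,\gamma(v)\}=2\langle p,v\rangle$ are scalar. They make $\cA$ an algebra over the locally compact space $Y=\{(\varrho,p):|p|\le\varrho\}$, where $p$ has the weak topology. We will use the following observation twice.

\begin{itemize}
\item[($*$)] Let $B$ be a bounded self-adjoint operator in a representation of $\Cl(H)$, with $B^2=\varrho^2$ and all $\{B,\gamma(v)\}$ scalar. Then $\{B,\gamma(v)\}=2\langle p,v\rangle$ for some $p\in H$. The operator $B-\gamma(p)$ anticommutes with $\gamma(H)$ and has square $t^2=\varrho^2-|p|^2$. So we get a representation of $\cA$ which factors through evaluation at $(t,p)$.
\end{itemize}

By ($*$), the fibres of $\cA$ over $Y$ are Clifford algebras, so $\cA$ is nuclear. Let $\cI$ be the ideal of the open set $Y^\circ=\{2|p|^2>\varrho^2\}$, and let $\cQ=\cA/\cI$. Thus $\cQ$ is the restriction of $\cA$ to $\{|p|\le|t|\}$. On that set $t^2+|p-\xi|^2\ge|\xi|^2/2$. Hence
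\begin{equation}\label{res}
\|(B-\gamma(\xi)+i)^{-1}\|_{\cQ}^2\le(1+|\xi|^2/2)^{-1}\qquad(\xi\in H).
\end{equation}

\begin{proposition}\label{IQ}
The $G$-space $X\times Y^\circ$ is proper, and $\cI\otimes\cQ$ is contractible.
\end{proposition}

\begin{proof}
Let $L\subset X\times Y^\circ$ be compact. By lower semicontinuity of the norm there is $\chi\in C_c(G)$, $0\le\chi\le1$, with $|\chi p|^2>\varrho^2/2$ on $L$. If $gL$ meets $L$, then $g\supp\chi$ meets $\supp\chi$. This proves properness.

Let $W$ be an isometry of $H$ and $\xi\perp WH$. The substitution $B\mapsto B-\gamma(\xi)$, $\gamma(v)\mapsto\gamma(Wv)$ defines an endomorphism of $\cQ$. Indeed, its value at $(t,p)$ is equivalent to evaluation at $(t',W^*p)$, where $t'^2=t^2+|(1-WW^*)p-\xi|^2\ge|W^*p|^2$.

Over $X\times Y^\circ$, first take $\xi=0$ and deform $W$ through isometries of the factor $\ell^2$, from the identity to the unilateral shift. Then take $\xi=\tau\nu$, with $\nu$ as in \eqref{nu}, and let $\tau\to\infty$. By \eqref{res} this is a contraction. It is equivariant and linear over $C_0(X\times Y^\circ)$, so it induces a contraction of $\cI\otimes\cQ$.
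\end{proof}

\begin{proposition}\label{dirac}
Let $A$ be a $G$-algebra.
\begin{enumerate}
\item If $x\in K_*((\cS\otimes A)\rtimes G)$ vanishes in $K_*((\cQ\otimes A)\rtimes G)$, then $x$ is in the image of $\mu$. If moreover $\cI\otimes A$ is contractible, then $x=0$.
\item For $y\in\Kt_*(G;\cS\otimes A)$ there is $y'\in\Kt_*(G;\cI\otimes A)$ whose image in $\Kt_*(G;\cA\otimes A)$ is $\beta_*y$, and such that $\mu(y')=0$ implies $y=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A left inverse of $\beta$.} Fix an orthonormal basis $(e_i)$ of $H$. The usual convexity argument gives an approximate unit $(k_l)$ of $\cK(H)$, made of diagonal operators of finite rank, such that $k_le_i=e_i$ for $i\le l$ and $\sum_l\|[k_l,U_g]\|$ converges locally uniformly on $G$. Then $\Theta=\sum_l(1-k_l)$ has compact resolvent, and $U_g\Theta U_g^*-\Theta$ is bounded, locally uniformly in $g$.

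Let $\cF=\mathrm{Sym}(H_{\mathbf C})\otimes\bigwedge(H_{\mathbf C})$. Write $a_i$ and $\psi_i$ for the bosonic and fermionic annihilation operators, $\epsilon$ for the fermionic parity, and put $\gamma(e_i)=\psi_i+\psi_i^*$. For a real symmetric $T$ let $D(T)=\sum T_{il}(a_i\psi_l^*+a_i^*\psi_l)$. Its square is the additive second quantization of $T^2$. Therefore
\begin{equation}\label{rel}
\|D(T')\eta\|\le\|T'\|\,\|D(T)\eta\|\qquad\text{if }T\ge1.
\end{equation}
For $0<\hbar\le1$ put $B_\hbar=t\epsilon+\hbar D(1+\hbar\Theta)$. Its resolvent lies in $\cS\otimes\cK(\cF)$. By \eqref{rel}, the resolvent is norm continuous in $\hbar$ and is $G$-invariant up to $O(\hbar)$, locally uniformly on $G$.

For $v,v'$ in the span of the $e_i$ we have $[B_\hbar^2,\gamma(v)]=O(\hbar^2)$ and $[\{B_\hbar,\gamma(v)\},\gamma(v')]=0$. With $z=(1+B_\hbar^2)^{-1}$, it follows that $[z,\gamma(v)]$ and $[\{B_\hbar z,\gamma(v)\},\gamma(v')]$ are $O(\hbar^2)$. Consider the algebra generated by the $f(B_\hbar)a$ modulo $J=C_0((0,1],\cS\otimes\cK(\cF))$. The hypotheses of ($*$) hold in each of its irreducible representations, so it is a quotient of $\cA$. Pulling back, we obtain an equivariant extension
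\[
0\to J\to\cD\to\cA\to0
\]
with $J$ contractible. It has a completely positive contractive section, since $\cA$ is nuclear.

Let $\alpha$ denote the inverse of $\cD\to\cA$, followed by evaluation at $\hbar=1$ and the Morita equivalence $\cS\otimes\cK(\cF)\sim\cS$. It makes sense in three settings:
\begin{itemize}
\item on $K_*((\,\cdot\otimes A)\rtimes G)$, by exactness;
\item in $KK^G$ after tensoring with $C_0(Z)$, for $Z$ proper and $G$-compact;
\item in $KK^G$ on the ideal $\cI_O$ of an invariant open set $O\subset X\times Y^\circ$ whose closure $\overline O$ is $G$-compact.
\end{itemize}
The last two follow from Lemma \ref{lift}. The ideals $\cI_O$ have inductive limit $\cI$.

In the first two settings $\alpha\beta=1$. Indeed, as $\tau$ goes from $1$ to $\infty$, the element $f(t\epsilon+\tau\hbar D(1+\hbar\Theta))$ tends to $f(t)$ times the vacuum projection. By \eqref{rel} this homotopy is asymptotically equivariant uniformly in $\tau$. It therefore defines an extension of $\cS$ by the contractible algebra $C([1,\infty],J)$, to which the same construction applies.

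\emph{Proof of (1).} By exactness and continuity, $\beta_*x$ comes from a class $x'\in K_*((\cI_O\otimes A)\rtimes G)$ for some $O$. By (F2), $x'$ is in the image of $\mu$. Hence so is $x=\alpha_*x'$. If $\cI\otimes A$ is contractible, then $\beta_*x=0$ and so $x=0$.

\emph{Proof of (2).} Put $\cS_0=C_0(-\frac14,\frac14)$. By Bott periodicity, $y$ is the product of a class $y_1\in KK^G_*(C_0(Z),A)$ with a generator of $K_1(\cS_0)=K_1(\cS)$. Define
\[
\vartheta:C_0(Z)\otimes\cS_0\to C_0(Z)\otimes\cA,\qquad\vartheta(f_1\otimes f)(z)=f_1(z)\,f(B-\gamma(\nu_z)).
\]
Scaling $\nu$ to zero deforms $\vartheta$ to $1\otimes\beta$. The image of $\vartheta$ is supported in
\[
L=\{(z,\varrho,p):\varrho^2-2\langle p,\nu_z\rangle+1\le\tfrac1{16}\},
\]
which is a $G$-compact subset of $Z\times Y^\circ$. For $O$ containing the projection of $L$, the product of the generator, $\vartheta$ and $y_1$ defines $y'_O\in\Kt_*(G;\cI_O\otimes A)$. These classes are compatible as $O$ grows. Let $y'$ be their common image. Then $y'$ maps to $\beta_*y$, and $\alpha_*y'_O=y$ because $\alpha\beta=1$ over $Z$.

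The morphism $\vartheta$ factors through a $C_0(\overline O)$-linear morphism defined on $C_0(L)\otimes\cS_0$. So $y_O'$ is represented by a class in $KK_*^{G\ltimes\overline O}(C_0(L),\cI_O\otimes A)$. Pushing forward along $L\to\overline O$, we see that $y'_O$ is in the image of the first map of (F2). If $\mu(y')=0$, then $\mu(y'_O)=0$ for large $O$. By (F2), $y'_O=0$, and hence $y=0$.
\end{proof}

\section{A space of paths}

Let $S\subset G$ be compact and symmetric, and suppose it contains $K=r(S)$. Choose $m\in C_c(G)$, $m\ge0$, whose restriction $m_x$ to $G^x$ is a unit vector for $x\in K$. Fix $b\in C_c^\infty(0,1)$ with $b\ge0$ and $\|b\|_2=1$.

Put $V=L^2(\R_+)\otimes H$. For an integer $n\ge2$, let $\Phi_t$ be $e^{-t/n}$ times the right shift by $t$, and let $\Lambda$ be the generator of this semigroup. A \emph{letter} from $r(g)$ to $s(g')$ is a triple $w=(g,g',t)$ with $g,g'\in S$ composable and $t\in[0,1]$. It defines an affine contraction
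\[
\phi_w\psi=\Phi_{1+t}U_{gg'}^{-1}\psi+t\,\Phi_1(b\otimes U_{g'}^{-1}m_{s(g)})+b\otimes m_{s(g')}.
\]
One should think of $\psi$ as the record of a path. For $t=0$ the map records the single step $gg'$, and for $t=1$ it records the two steps $g$ and $g'$.

For $x\in K$, let $\Sigma_x$ be the set of limits $\lim_l\phi_{w_1}\cdots\phi_{w_l}(0)$, where $w_1$ ends at $x$ and $w_{i+1}$ ends where $w_i$ begins. These sequences of letters form a compact space, and the convergence is uniform in the graph norm of $\Lambda$. So $\Sigma=\{(x,\psi):\psi\in\Sigma_x\}$ is compact, and $\Lambda\psi$ is continuous on it.

We write $\|\cdot\|_1$ and $\|\cdot\|_{HS}$ for the trace norm and the Hilbert--Schmidt norm.

\begin{proposition}\label{pos}
For every $\eps>0$ there are $n$ and a nowhere vanishing map
\[
\xi:X\times V\to H,\qquad\xi_x(\psi)=\xi^0+\sum_{i=1}^l\chi_i(x)\,\xi^i(\psi),
\]
with $\xi^0$ constant, $\chi_i\in C_c(X)$, and $\xi^i$ smooth with finite dimensional range, which satisfies the following. For $(x,\psi)\in\Sigma$ and every letter $w=(g,g',t)$ starting at $x$,
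\begin{equation}\label{three}
\begin{gathered}
|\xi_x(\psi)|>1,\qquad\|D\xi_x(\psi)\|_1+|D\xi_x(\psi)\Lambda\psi|<\eps,\\
|U_{gg'}\xi_{s(g')}(\phi_w\psi)-\xi_x(\psi)|<\eps.
\end{gathered}
\end{equation}
\end{proposition}

\subsection{Two lemmas}

\begin{lemma}\label{length}
Let $L\subset G$ be compact.
\begin{enumerate}
\item There is $C$ such that for every compact $F\subset G$ there is $C_F$ with $\lambda^x(L^lF)\le C_FC^l$ for all $x$ and $l\geq1$.
\item There is a continuous $\ell:G\to\R$ such that $|\ell(ga)-\ell(a)|$ is bounded for $g\in L$, and $e^{-\ell}$ is a limit of compactly supported functions for the norm $\sup_x\|\cdot\|_{L^2(G^x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $f\ge0$ in $C_c(G)$ with $\int f\,d\lambda^x=1$ for $x\in s(L)$, and put $N=\supp f\cup r(L)$. Take $\chi,\chi_F\ge0$ in $C_c(G)$ with $\chi\ge\|f\|_\infty$ on $N^{-1}LN$ and $\chi_F\ge1$ on $N^{-1}F$. Let $a=g_1\cdots g_la'\in L^lF$. The substitution $y_i=g_1\cdots g_iu_i$ shows that
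\[
\chi^{*l}*\chi_F(a)=\int\chi(y_1)\chi(y_1^{-1}y_2)\cdots\chi_F(y_l^{-1}a)\ge\int\prod_if(u_i)=1.
\]
So the volume is at most $\|\chi\|_I^l\|\chi_F\|_I$.

(2) We may assume $L$ symmetric. Take $\chi\in C_c(G)$ with $0\le\chi\le1$ and $\chi=1$ on $L$. For $f\ge0$ in $C_c(G)$ put $Mf(a)=\max_g\chi(g)f(g^{-1}a)$. This function is in $C_c(G)$, because $r$ is open. By (1), the $L^2$ norms of $M^lf$ are at most $C_fC^l$, with $C\geq 1$ independent of $f$. Choose $f_i\ge0$ in $C_c(G)$ without a common zero, and set
\[
k=\sum_{i,l}\delta_i(2C)^{-l}M^lf_i,
\]
with $\delta_i>0$ so small that the series converges both uniformly and in the stated norm. Then $k>0$, and $k(g^{-1}a)\le2Ck(a)$ for $g\in L$. Put $\ell=-\log k$.
\end{proof}

The next lemma replaces the identity map, on a set of bounded entropy, by a nearby map with a smaller derivative. We write $\Ent(p|\pi)=\int\log(dp/d\pi)\,dp$.

\begin{lemma}\label{denoise}
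Let $\pi$ be a probability measure on the unit sphere of $H$, and let $0<\sigma_0<\sigma_1$. There is a smooth map $\Psi:H\to H$ with $|\Psi|\le1$ and the following property. If $\eta\in H$ and some probability measure $p_0$ satisfies
\[
\Ent(p_0|\pi)+\sigma_1\int|\zeta-\eta|^2dp_0(\zeta)\le M,
\]
then
\[
|\Psi(\eta)-\eta|^2\le\frac{2M}{\sigma_0},\qquad\|D\Psi(\eta)\|_{HS}^2\le\frac{2M}{\log(\sigma_1/\sigma_0)}.
\]
\end{lemma}

\begin{proof}
For $\theta\in H$ let $\pi_\theta$ be the probability measure proportional to $e^{\langle\theta,\zeta\rangle}\pi(d\zeta)$, and let $y(\theta)$ be its mean. The derivative of $y$ is the covariance operator of $\pi_\theta$. The equation
\begin{equation}\label{impl}
\theta+\sigma y(\theta)=2\sigma\eta
\end{equation}
has a unique solution, the minimizer of the strongly convex function
$\frac12|\theta-2\sigma\eta|^2+\sigma\log\int e^{\langle\theta,\zeta\rangle}d\pi$. By the implicit function theorem it is smooth in $(\sigma,\eta)$. Let $p_\sigma$ and $y_\sigma(\eta)$ be the corresponding measure and mean, and let $J\ge0$ be $\sigma$ times the covariance of $p_\sigma$. Differentiating \eqref{impl} gives $Dy_\sigma=2J(1+J)^{-1}$.

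For a probability measure $p$ on the sphere put
\[
Q(p)=\int|\zeta-\eta|^2dp+\Big|\int\zeta\,dp-\eta\Big|^2.
\]
Since $4u^2/(1+u)^2\le u$ for $u\ge0$, we have
\begin{equation}\label{hs}
\|Dy_\sigma\|_{HS}^2\le\operatorname{tr}J\le\sigma Q(p_\sigma).
\end{equation}
Because $|\zeta|=1$, equation \eqref{impl} says that $p_\sigma$ is a critical point of the convex functional $\Ent(p|\pi)+\frac\sigma2Q(p)$. So $p_\sigma$ is its minimizer. The minimum $F(\sigma)$ satisfies $F\ge0$, $F'(\sigma)=\frac12Q(p_\sigma)$ and $F(\sigma_1)\le M$. For $\sigma_0\le\sigma\le\sigma_1$ it follows, using \eqref{hs}, that
\[
|y_\sigma-\eta|^2\le Q(p_\sigma)\le\frac{2M}{\sigma_0},\qquad
\int_{\sigma_0}^{\sigma_1}\|Dy_\sigma\|_{HS}^2\frac{d\sigma}\sigma\le2M.
\]
Let $\Psi$ be the average of $y_\sigma$ over $[\sigma_0,\sigma_1]$ for the measure $d\sigma/\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{pos}}

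In this proof the constants $C$ depend on $G$, $S$, $m$ and $b$, but not on $n$, $x$, $\psi$ or the number $T$ introduced below.

\emph{Step 1: reading the path.} Every $\psi\in\Sigma_x$ is a sum of nonnegative pulses,
\[
\psi=\sum_{i\ge0}c_i\,\Phi_{t_i}(b\otimes U_{g_i}m_{s(g_i)}).
\]
Here $g_0=x$, $g_{i+1}\in g_iS$, $0\le c_i\le1$, $c_{2i}=1$, $0=t_0\le t_1\le\cdots$ and $1\le t_{2i+2}-t_{2i}\le2$.

Let $\Sigma'_x=\bigcup_{0\le t\le n}\Phi_t\Sigma_x$, and let $I_k=[n+3k,n+3k+3]$ for $1\le k\le n$. For $\psi\in\Sigma'_x$, each $I_k$ contains a whole pulse of even index, so $\int_{I_k}|\psi|^2\ge e^{-14}$. Each $I_k$ also meets only a bounded number of pulses. Hence the probability densities
\[
q_k(y)=\int_{I_k}\psi(\tau,y)^2d\tau\Big/\int_{I_k}|\psi(\tau)|^2d\tau\qquad(y\in G^x)
\]
are bounded by $C$.

Let $N=\supp m$. Let $L$ be a compact symmetric set containing $r(L)$, $S$, $N$ and $N^{-1}S^{30}N$. Then
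\begin{equation}\label{near}
\supp q_1\subset L^{2n+15},\qquad(\supp q_k)^{-1}\supp q_{k'}\subset L\quad\text{if }|k-k'|\le1.
\end{equation}
The second inclusion also holds if one of the two densities is computed after a time shift of at most $1$.

\emph{Step 2: a unit vector attached to the path.} Take $\ell$ from Lemma \ref{length} for this $L$, and put
\[
\ell_\psi(a)=\frac1n\sum_{k=1}^n\int\ell(y^{-1}a)\,q_k(y)\,d\lambda^x(y),\qquad
\eta_x(\psi)=\frac{e^{-\ell_\psi}}{\|e^{-\ell_\psi}\|}\in L^2(G^x).
\]
For fixed $n$ the function $\ell_\psi-\ell$ is uniformly bounded. It depends continuously on $a$ and on the sequence of letters. Since the $L^2$ tails of $e^{-\ell}$ are uniformly small, $\eta_x(\psi)$ is continuous in $(x,\psi)$. It depends only on the restriction of $\psi$ to $[n,\infty)$, and it commutes with left translations.

For fixed $x$ we extend $\eta_x$ to a smooth map on $V$ as follows. In the formula for $\ell_\psi-\ell$, use only the component of $\psi$ in the first copy of $L^2(G^x)$, restricted to $L^{3n+15}$. Replace each denominator $u$ by a smooth positive function of $u$ which equals $u$ for $u\ge e^{-15}$.

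Let $\psi\in\Sigma'_x$, let $\psi_k$ be its restriction to $I_k$, and let $\bar\ell_k$ be the mean of $\ell(y^{-1}a)$ for $q_k$. The gradient of $\ell_\psi(a)$ with respect to $\psi$ is
\[
\frac2n\sum_k\big(\ell(y^{-1}a)-\bar\ell_k\big)\frac{\psi_k}{\|\psi_k\|^2}.
\]
By \eqref{near}, $|\ell(y^{-1}a)-\bar\ell_k|\le C$ on $\supp q_k$. The terms of the sum are orthogonal, so the squared norm of the gradient is at most $C/n$ for every $a$. Consequently
\begin{equation}\label{bcg}
\|D\eta_x(\psi)\|_{HS}^2\le\int\eta_x(\psi)(a)^2\,|\nabla\ell_\psi(a)|^2d\lambda^x(a)\le C/n.
\end{equation}

\emph{Step 3: entropy.} Let $\Omega\subset(G^x)^n$ be the set of $\mathbf y=(y_k)$ with $y_1\in L^{2n+15}$ and $y_k^{-1}y_{k+1}\in L$. By Lemma \ref{length} its volume is at most $C^n$. Put
\[
\ell_{\mathbf y}(a)=\frac1n\sum_k\ell(y_k^{-1}a),\qquad\zeta(\mathbf y)=e^{-\ell_{\mathbf y}}/\|e^{-\ell_{\mathbf y}}\|.
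\]
Let $\pi$ be the law of $\zeta$ for the normalized volume of $\Omega$. It does not depend on $\psi$.

Given $\psi\in\Sigma'_x$, choose the $y_k$ independently with densities $q_k$, and let $p_0$ be the resulting law of $\zeta$. By \eqref{near}, $p_0\le C^n\pi$, so $\Ent(p_0|\pi)\le Cn$. For each $a$, the random variable $\ell_{\mathbf y}(a)-\ell_\psi(a)$ is the average of $n$ independent centred variables bounded by $C$. Hence
\[
\int|\zeta-\eta_x(\psi)|^2dp_0\le4\int\eta_x(\psi)(a)^2\,\mathbf E\big(e^{\ell_\psi(a)-\ell_{\mathbf y}(a)}-1\big)^2d\lambda^x(a)\le C/n.
\]
Apply Lemma \ref{denoise} with $\sigma_0=n^{3/2}$, $\sigma_1=n^2$ and $M=Cn$, and put $\eta'_x=\Psi\circ\eta_x$. By \eqref{bcg}, on $\Sigma'_x$ we have
\begin{equation}\label{gain}
|\eta'_x-\eta_x|\le Cn^{-1/4},\qquad\|D\eta'_x\|_1\le\|D\Psi\|_{HS}\|D\eta_x\|_{HS}\le\frac C{\sqrt{\log n}}.
\end{equation}

\emph{Step 4: averaging in time.} For $1\le T\le n-2$ put
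\[
\Xi_x(\psi)=\frac{C_0}{\sqrt T}\int_0^T\eta_x(\Phi_t\psi)\,dt,\qquad
\Xi'_x(\psi)=\frac{C_0}{\sqrt T}\int_0^T\eta'_x(\Phi_t\psi)\,dt.
\]
Let $\psi\in\Sigma_x$. The vectors $\eta_x(\Phi_t\psi)$ are positive functions. If $|t-t'|\le1$, the corresponding functions $\ell_{\Phi_t\psi}$ and $\ell_{\Phi_{t'}\psi}$ differ by at most $C$, by Step 1. So the two vectors have inner product at least $1/C$. We can therefore choose $C_0$, independent of $n$ and $T$, such that $|\Xi|\ge2$ on $\Sigma$.

The pulses added by a letter $w=(g,g',t)$ lie in $[0,2]$, so $\eta$ does not see them after a shift by $t'\le T$. Thus
\[
U_{gg'}\eta_{s(g')}(\Phi_{t'}\phi_w\psi)=\eta_x(\Phi_{t'+1+t}\psi).
\]
It follows that $|U_{gg'}\Xi_{s(g')}(\phi_w\psi)-\Xi_x(\psi)|\le4C_0/\sqrt T$. Moreover
\[
|D\Xi'_x(\psi)\Lambda\psi|=\frac{C_0}{\sqrt T}\,|\eta'_x(\Phi_T\psi)-\eta'_x(\psi)|\le\frac{2C_0}{\sqrt T}.
\]
We may assume $\eps<1$. Choose $T$ with $4C_0/\sqrt T<\eps/8$, and then take $n$ large. By \eqref{gain}, the map $\xi=\Xi'_x$ satisfies, for $\psi\in\Sigma_x$,
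\begin{equation}\label{conv}
|\xi(\psi)-\Xi_x(\psi)|<\eps/8,\qquad\|D\xi(\psi)\|_1+|D\xi(\psi)\Lambda\psi|<\eps/2.
\end{equation}

\emph{Step 5: gluing.} The inequalities \eqref{conv} remain true after composing $\Xi'_x$ with a large finite rank projection. They then define an open subset of $\Sigma$ containing the fibre over $x$. By compactness, the same map satisfies them over a neighbourhood of $x$. They are also convex in $\xi$, so a finite partition of unity over $K$ gives a map satisfying \eqref{conv} on all of $\Sigma$. Finally add a nonzero constant vector of norm less than $\eps/8$, orthogonal to the range of that map. The result vanishes nowhere and satisfies \eqref{three}.\qed

\section{The transfer}

Let $v_0=1-2i(B+i)^{-1}$. It is an invariant unitary of $\cQ^+$, and the image of a generator of $K_1(\cS)$. The goal of this section is the following vanishing theorem.

\begin{theorem}\label{vanish}
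For every $G$-algebra $A$ and every $x\in K^c(A)$, the product $j(x)\times[v_0]$ is zero in $K_1((A\otimes\cQ)\rtimes G)$.
\end{theorem}

Write $x=[e]-[p]$, where $p$ is the scalar part of $e$. Under Bott periodicity, $j(x)$ corresponds to the loop $(ze+1-e)(z^{-1}p+1-p)$. This loop and its inverse differ from $1$ by compactly supported elements. After changing $A$, it therefore suffices to prove that $[u]\times[v_0]=0$ whenever
\[
u=1+a,\qquad u^{-1}=1+a',\qquad a,a'\in C_c(G;A).
\]
Choose $S$ as in Section 4, containing the supports of $a$ and $a'$. Let $0<\eps<1$, and take $n$ and $\xi$ from Proposition \ref{pos}. \emph{From now on $C$ denotes constants independent of $\eps$ and $n$.}

\subsection{A finite dimensional model}

Let $W\subset L^2(\R_+)$ be the span of the functions $\tau^ke^{-\tau}$ with $k\le k_0$. Let $H_0\subset H$ be finite dimensional, and let $P=P_W\otimes P_0$ be the projection onto $V_0=W\otimes H_0$. The spaces $W$ have dense union and are invariant under $\Phi_t^*$. So the compressions $\Phi^0_t=e^{t\Lambda_0}$ of $\Phi_t$ to $V_0$ form a semigroup, with $P\Phi_t=\Phi^0_tP$ and $P\Lambda=\Lambda_0P$. The norm of $\Lambda_0$ does not depend on $H_0$.

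Put $U^0_g=P_0U_g^{-1}P_0$ and $b_x=P(b\otimes m_x)$. Define affine maps of $V_0$ by
\begin{align*}
\varphi_g\psi&=\Phi^0_1U^0_g\psi+b_{s(g)},\\
\varphi_{g,g',t,z}\psi&=\Phi^0_{1+t}\big((1-t)U^0_{gg'}+tU^0_{g'}U^0_g\big)\psi+t\,\Phi^0_1U^0_{g'}(b_{s(g)}+z)+b_{s(g')}.
\end{align*}
Their linear parts commute with $\Lambda_0$ and have norm at most $e^{-1/n}$. We have
\begin{equation}\label{ends}
\varphi_{g,g',0,z}=\varphi_{gg'},\qquad\varphi_{g,g',1,z}=\varphi_{g'}\circ(\varphi_g+z).
\end{equation}
A \emph{move} from $r(g)$ to $s(g')$ is a map $\varphi=\varphi_{g,g',t,z}+z'$, where $(g,g',t)$ is a letter and $z,z'\in V_0$ have norm at most $\delta_0$. Let $N_x$ be the open $\delta$-neighbourhood of $P\Sigma_x$ in $V_0$.

\begin{lemma}\label{model}
One can choose $W$, $H_0$, $\delta$, $\delta_0$, an integer $n_0$ and open balls $\bB'\subset\bB$ centred at $0$ in $V_0$, with all $N_x\subset\bB$, such that the following holds.
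\begin{enumerate}
\item Every move sends $\bB$ into $\bB'$, and the $2\delta_0$-neighbourhood of $\bB'$ lies in $\bB$.
\item A move from $x$ to $x'$ sends $N_x$ into $N_{x'}$. Any $n_0$ consecutive moves ending at $x'$ send $\bB$ into $N_{x'}$.
\item For a move $\varphi$ from $x$ and $\psi\in N_x$, the three vectors $\Lambda_0(\varphi\psi)$, $D\varphi(\Lambda_0\psi)$ and $\partial_t\varphi(\psi)$ are within distance $C$ of one another.
\item The inequalities \eqref{three} hold for $\psi\in N_x$, with $\Lambda_0$ in place of $\Lambda$ and moves in place of the $\phi_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness there is $\delta_1\in(0,1)$ such that \eqref{three} survives changes of $\psi$, $\Lambda\psi$ and $\phi_w\psi$ by less than $\delta_1$. Choose $W$ such that $P_W$ displaces $\psi$ and $\Lambda\psi$ by less than $\delta_1/3$ on $\Sigma$. Then choose $\delta$ with $(1+\|\Lambda_0\|)\delta<\delta_1/3$.

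As $H_0$ increases, the vectors
\[
(1-P_0)\psi,\quad(1-P_0)\Lambda\psi,\quad(U^0_{g'}U^0_g-U^0_{gg'})P\psi,\quad\varphi_{g,g',t,0}P\psi-P\phi_{(g,g',t)}\psi
\]
tend to zero uniformly in $\psi\in\Sigma$ and in the letter. Take $H_0$ so large that their norms are less than $\delta'=(1-e^{-1/n})\delta/4$, and then $\delta_0$ with $(1+\|\Lambda_0\|)\delta_0<\delta'$.

A move sends a point at distance $\rho$ from $P\psi$ to a point at distance at most $e^{-1/n}\rho+3\delta'$ from $P\phi_w\psi$. This gives (4), and also (1) and (2) for suitable large balls and large $n_0$. For (3), note that $\Lambda_0(\varphi\psi)-D\varphi(\Lambda_0\psi)=\Lambda_0\varphi(0)$ has norm at most $2\|\Lambda b\|+2\le C$. Finally,
\[
\partial_t\varphi(\psi)-D\varphi(\Lambda_0\psi)=\Phi^0_{1+t}(U^0_{g'}U^0_g-U^0_{gg'})\psi+\Phi^0_1U^0_{g'}(b_{s(g)}+z)
\]
has norm at most $5$ on $N_x$.
\end{proof}

\subsection{The transferred element}

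Let $E$ be the Hilbert space of $L^2$ forms $\omega$ on $\bB$ with $d\omega\in L^2$, with the graph norm. It is graded by parity, and $d$ is bounded on it. Let $\kappa$ be a smooth probability density supported in $\{|z|\le\delta_0\}$, and put $R\omega=\int\kappa(z')\,\omega(\cdot+z')\,dz'$. This operator is bounded from $E$ to the $C^k$ forms on $\overline{\bB'}$, for every $k$. Define
\[
T_g=\varphi_g^*R,\qquad h_{g,g'}=\int\kappa(z)\int_0^1\varphi_{g,g',t,z}^*\,\iota(\partial_t\varphi_{g,g',t,z})R\;dt\,dz.
\]
These are compact operators on $E$, norm continuous in $g$ and $g'$. By \eqref{ends} and the homotopy formula,
\begin{equation}\label{hom}
T_gT_{g'}-T_{gg'}=dh_{g,g'}+h_{g,g'}d.
\end{equation}

Put $\tilde a(g)=a(g)\otimes T_g$, $\tilde a'(g)=a'(g)\otimes T_g$, $\mathsf u=1+\tilde a$ and $\mathsf u'=1+\tilde a'$. Since $a+a'+a'*a=0$, equation \eqref{hom} gives $1-\mathsf u'\mathsf u=d\mathsf h+\mathsf hd$, where
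\[
\mathsf h(g'')=-\int a'(g)\,g\big(a(g^{-1}g'')\big)\otimes h_{g,\,g^{-1}g''}\,d\lambda^{r(g'')}(g).
\]
This is where we use that $u$ has a compactly supported inverse. In the same way, $1-\mathsf u\mathsf u'=d\mathsf k+\mathsf kd$.

We now take the torsion of $\mathsf u$. On $E\oplus E$, with the opposite grading on the second summand, put
\[
\partial=\begin{pmatrix}d&\mathsf u\\0&-d\end{pmatrix},\qquad
\sigma=\begin{pmatrix}\mathsf k&0\\\mathsf u'&-\mathsf h\end{pmatrix}
\begin{pmatrix}1&\mathsf u\mathsf h-\mathsf k\mathsf u\\0&1\end{pmatrix}.
\]
The anticommutator of $\partial$ with the first factor of $\sigma$ is the inverse of the second factor. Hence $\partial\sigma+\sigma\partial=1$. It follows that $\sigma^2$ commutes with $\partial$, and that $\Delta=\partial+\sigma\partial\sigma$ is an odd involution. Modulo $C_c(G;A\otimes\cK(E\oplus E))$ it equals the involution $\Delta_0=\left(\begin{smallmatrix}d&1\\1&-d\end{smallmatrix}\right)$.

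Let $\tilde u$ be the restriction of $\Delta\Delta_0$ to the even part of $E\oplus E$, which we identify with $E$. Then $\tilde u^{\pm1}-1$ are given by universal polynomials in $d$, the parity projections, and $\tilde a,\tilde a',\mathsf h,\mathsf k$. Every monomial contains one of the last four elements.

\begin{lemma}\label{same}
$[\tilde u]=[u]$ in $K_1(A\rtimes G)$.
\end{lemma}

\begin{proof}
The construction only uses affine maps from $\bB$ to $\bB'$ satisfying \eqref{ends}, and it depends continuously on them. First deform $t\mapsto\varphi_{g,g',t,z}$ linearly to the segment joining its ends. Then replace $\varphi_g$ by $\theta\varphi_g$, still using segments, and let $\theta$ decrease to $0$. At the end $h=0$, and $T_g$ is a fixed rank one even idempotent $\Pi$ with $d\Pi=\Pi d=0$. On the kernel of $\Pi$ we have $\Delta=\Delta_0$. On its image, $\Delta=\left(\begin{smallmatrix}0&u\\u^{-1}&0\end{smallmatrix}\right)$. So $\tilde u$ has become $1+a\otimes\Pi$.
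\end{proof}

\subsection{Commutators}

For $\tau\ge0$ consider the function with unitary values in $\cQ^+$
\[
v_\tau(x,\psi)=1-2i\big(B-\tau\gamma(\xi_x(\psi))+i\big)^{-1}.
\]
Multiplication by it is a multiplier of $(A\otimes\cK(E)\otimes\cQ^+)\rtimes G$. On $X\times\bB$ the map $\xi$ is bounded away from zero, and it is bounded together with its derivative. By \eqref{res}, the multiplier is therefore norm continuous for $\tau\in[0,\infty]$, with $v_\infty=1$. Write $v=v_\tau$.

Represent $\cQ^+$ faithfully on a Hilbert space, and consider forms with values in that space. For a form $\omega$ at a point $\psi$, and for a smooth form on $N_x$, define respectively
\[
|\omega|_\psi=|\omega|+|\iota(\Lambda_0\psi)\omega|,\qquad
\|\omega\|_x=\sup_{\psi\in N_x}\big(|\omega(\psi)|_\psi+|d\omega(\psi)|_\psi\big).
\]
We regard $T_g$ as an operator from $\|\cdot\|_{s(g)}$ to $\|\cdot\|_{r(g)}$, and we write $[v,T_g]=v_{r(g)}T_g-T_g\,g(v_{s(g)})$. The same conventions apply to $h_{g,g'}$, with $gg'$ in place of $g$.

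\begin{lemma}\label{est}
For these norms, the operators $d$, $v^{\pm1}$, $T_{gg'}$ and $h_{g,g'}$, with $g,g'\in S$, are bounded by $C$. The commutators $[v,d]$, $[v,T_{gg'}]$ and $[v,h_{g,g'}]$ are bounded by $C\eps$. The constant does not depend on $\tau$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a move and $\psi\in N_x$. Put $X_1=D\varphi(\Lambda_0\psi)$ and $X_2=\partial_t\varphi(\psi)$. Pull-back by $D\varphi$ is a contraction of the exterior algebra. Also $\iota(\Lambda_0\psi)\varphi^*=\varphi^*\iota(X_1)$ and $\iota(X_1)\iota(X_2)=\iota(X_1-X_2)\iota(X_2)$. By Lemma \ref{model}(3),
\[
|\varphi^*\omega|_\psi+|\varphi^*\iota(X_2)\omega|_\psi\le C|\omega|_{\varphi\psi}.
\]
With Lemma \ref{model}(2) and \eqref{hom}, this bounds $T$ and $h$.

Let $\mathcal R$ be the resolvent in the definition of $v$. On $N_x$ we have $|\xi|>1$, so $\tau\|\mathcal R\|^2\le1$ by \eqref{res}. Write a singular value decomposition $D\xi_x(\psi)=\sum_is_i\,f_i\otimes e_i^*$ on $V_0$. Then
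\[
[d,v]=-2i\tau\sum_is_i\,(e_i^*\wedge)\otimes\mathcal R\gamma(f_i)\mathcal R.
\]
This operator has norm at most $2\sum_is_i\le2\eps$; here the trace norm is needed. Its anticommutator with $\iota(\Lambda_0\psi)$ has norm at most $2|D\xi_x(\psi)\Lambda_0\psi|\le2\eps$. Since $[d,v]$ anticommutes with $d$, we get the bounds for $[v,d]$ and $v^{\pm1}$.

By the resolvent identity and the last inequality of \eqref{three}, the values $v(x,\psi)$ and $(gg')\big(v(s(g'),\varphi\psi)\big)$ differ by at most $2\eps$. This bounds $|[v,T]\omega|_\psi$ and $|[v,h]\omega|_\psi$. The exterior derivatives of these two forms are bounded by means of
\begin{align*}
d[v,T]&=[d,v]T-T[d,v]+[v,T]d,\\
d[v,h]&=[d,v]h+h[d,v]+[v,\,T_gT_{g'}-T_{gg'}]-[v,h]d.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $p=\mathrm{diag}(1,0)$. Conjugating $p$ by the standard path from $1$ to $\mathrm{diag}(\tilde u,\tilde u^{-1})$ gives a loop of idempotents $e$. By Lemma \ref{same}, $[e]-[p]$ is the suspension of $[u]$. Consider
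\[
w_\tau=(ev_\tau e+1-e)(pv_\tau^{-1}+1-p),\qquad\tau\in[0,\infty].
\]
It differs from $1$ by a matrix over the suspension of $(A\otimes\cK(E)\otimes\cQ)\rtimes G$. We have $w_\infty=1$. Since $v_0$ commutes with $e$, the element $w_0$ represents $([e]-[p])\times[v_0]$. It remains to show that every $w_\tau$ is invertible if $\eps$ is small.

We have $(eve)(ev^{-1}e)=e+\mathsf r$, with $\mathsf r=e[v,e-p]v^{-1}e$. We claim that the spectral radius of $\mathsf r$ is at most $C\eps$.

By the Leibniz rule, the entries of $\mathsf r$ are combinations of a bounded number of monomials of bounded length, with bounded coefficients. Each monomial contains a commutator with $v$. Each also contains one of $\tilde a,\tilde a',\mathsf h,\mathsf k$, possibly inside that commutator. A product of $l$ such monomials is an integral, over at most $Cl$ composable elements of $S$, of a tensor product. The first factor is a product of translates of values of $a$ and $a'$. The second is a product $W_1\cdots W_l$ of words in the operators of Lemma \ref{est} and their translates by $G$, which satisfy the same bounds.

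We estimate the norm of $W_1\cdots W_l$ on $E$ in three parts. Below, $M$ may depend on $\eps$ but not on $l$.
\begin{itemize}
\item The word $W_l$ contains a smoothing operator. So it has norm at most $M$ from $E$ to the relevant norm $\|\cdot\|_x$.
\item Each of $W_{n_0+1},\dots,W_{l-1}$ has norm at most $C\eps$ for the norms $\|\cdot\|_x$, by Lemma \ref{est}.
\item The product $W_1\cdots W_{n_0}$ pulls forms back along at least $n_0$ consecutive moves. By Lemma \ref{model}(2), it only uses the values of a form and its differential on the relevant $N_x$. So it has norm at most $M$ from $\|\cdot\|_x$ to $E$.
\end{itemize}
The integrations contribute at most $\max(1,\|a\|_I,\|a'\|_I)^{Cl}$. Hence
\[
\|\mathsf r^l\|\le M^2C^l\eps^{\,l-n_0-1},
\]
which proves the claim. The same argument applies to $(ev^{-1}e)(eve)=e-ev^{-1}[v,e-p]e$. For $\eps<1/C$, all the $w_\tau$ are invertible.
\end{proof}

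\section{The compactly supported index}

\begin{proof}[Proof of Theorem \ref{main}]
(2) Let $x\in K^c(A)$. By Theorem \ref{vanish}, the suspension of $j(x)$ in $K_1((\cS\otimes A)\rtimes G)$ satisfies the hypothesis of Proposition \ref{dirac}(1). So it lies in the image of $\mu$, and by Bott periodicity so does $j(x)$. The other inclusion follows from $\mu=j\mu_c$.

Since $\cI\otimes\cQ$ is contractible by Proposition \ref{IQ}, the same argument gives
\begin{equation}\label{zero}
j=0\quad\text{on }K^c(\cQ\otimes A),\quad\text{for every }G\text{-algebra }A.
\end{equation}

(1) Suppose $\mu_c(y)=0$. The functor $K^c$ is split exact. After including $C_0(\R^2)$ in $C(S^2)$, multiplication by the Bott class is the difference of two maps induced by $*$-homomorphisms. So $\mu_c$ also kills the product of $y$ with the Bott class. We may therefore assume that $y\in\Kt_0(G;\cS\otimes A)$.

Take $y'$ from Proposition \ref{dirac}(2). The image of $\mu_c(y')$ in $K^c(\cA\otimes A)$ is $\beta_*\mu_c(y)=0$. Represent $\mu_c(y')$ by an algebraic class $x$. By the definition of $K^c$, there is a class $z$ over $C([0,1],\cA)\otimes A$ such that $e_0z$ is the image of $x$ and $e_1z=0$.

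The mapping cylinder $\{f\in C([0,1],\cA):f(0)\in\cI\}$ is a split extension of $\cI$. So $x+(z-e_0z)$ defines a class over the cylinder, which restricts to $x$ at $0$ and vanishes at $1$. Algebraic $K_0$ is half exact, so this class lifts to a class $z'$ over $\mathcal C\otimes A$, where
\[
\mathcal C=\{f\in C_0([0,1),\cA):f(0)\in\cI\}.
\]
The surjection $\mathcal C\to C_0((0,1),\cQ)$ has contractible kernel. It therefore induces an isomorphism on the $K$-theory of the crossed products. By \eqref{zero}, $j(z')=0$. Evaluating at $0$ gives $\mu(y')=j(x)=0$. By Proposition \ref{dirac}(2), $y=0$.
\end{proof}

Let now $G$ be a Hausdorff Lie groupoid with compact base. A class $\sigma\in K^0(A^*G)$ is represented by the unitary symbol of a compactly supported elliptic $G$-operator $P$ of order zero. Acting on the fibres $G^x$, this operator defines a cycle for $KK^G(C_0(G),C(X))$. Its class $[\sigma]\in\Kt_0(G)$ is the topological class of the introduction. By \cite{CR1}, $\ind_a^{h,k}(\sigma)$ is the class of $\ind P$ in $K_0^{h,k}(G)$.

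\begin{corollary}\label{index}
Let $k\ge0$.
\begin{enumerate}
\item If $\ind_a^{h,k}(\sigma)=\ind_a^{h,k}(\sigma')$, then $[\sigma]=[\sigma']$ in $\Kt_0(G)$.
\item Let $\chi$ be a morphism from $\Kt_0(G)$ to a divisible group, such as $\mathbf C$ or $\mathbf Q/\mathbf Z$. There is a morphism $\tilde\chi$ on $K_0^{h,k}(G)$ with $\tilde\chi(\ind_a^{h,k}(\sigma))=\chi([\sigma])$ for all $\sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $c$ be a cut-off function for the proper $G$-space $G$. For a compactly supported invariant operator $P$ put $\widehat P(g)=c\,P\,g(c)$. The map $P\mapsto\widehat P$ is multiplicative, $\widehat1$ is the idempotent $p$ of Section 2, and $\widehat P=pPp$. It sends $C_c(G)$ into $C_c(G;\cK(L^2G))$, and likewise for $G\times[0,1]$. Together with \eqref{stab}, it induces a morphism $K_0^{h,k}(G)\to K^c(C(X))$. By naturality of the index, this morphism sends $\ind P$ to $\mu_c[\sigma]$. Now (1) follows from the injectivity of $\mu_c$. For (2), extend $\chi$ along $\mu_c$, using divisibility.
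\end{proof}

Composing Theorem \ref{main}(2) with the quotient map to the reduced crossed product describes the image of the Baum--Connes map in general.

\begin{corollary}
A class in $K_0(A\rtimes_rG)$ lies in the image of the Baum--Connes assembly map if and only if it comes from $K_0(C_c(G;A\otimes\cK))$.
\end{corollary}

\begin{remark}
Theorem \ref{main}(2) says that $K^c(A)=\operatorname{im}\mu_c+\ker j$. We do not prove that $\mu_c$ is surjective. The morphisms $\tilde\chi$ of Corollary \ref{index} are not canonical, and we do not claim that they come from cyclic cocycles.
\end{remark}

\end{document}
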